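\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\mc}{\mathcal}
\newcommand{\hk}{hyper-K\"ahler }
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title{Rational curves on Lagrangian fibrations over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
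Bogomolov and Tschinkel conjectured that every algebraic point of a simply connected variety with trivial canonical class over a finite field lies on a rational curve. We give a criterion for a variety over $\Fp$ with two abelian fibrations to have a stronger property: any two closed points are joined by a chain of rational curves. As an application, we prove this property, and hence the conjecture, for the reductions in large characteristic of every projective \hk manifold of dimension $\ge 4$ with $b_2\ge 5$ that has an isotropic divisor class. This includes those with a Lagrangian fibration and those of Picard number $\ge 5$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the following question, to which Bogomolov and Tschinkel conjectured a positive answer \cite{BT05}.

\begin{question}
Let $X$ be a smooth projective simply connected variety over $\Fp$ with trivial canonical class. Does every closed point of $X$ lie on a rational curve?
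\end{question}

Such a variety is usually not uniruled, so the curves cannot have bounded degree, and the analogous statement over an uncountable field is false. The evidence in \cite{BT05} comes from quotients of abelian varieties, such as Kummer surfaces, where endomorphisms can be used to move a given rational curve.

Our first result replaces the abelian variety by a pair of abelian fibrations. It uses the notion of a \emph{connecting family} (Definition \ref{def-conn}). Roughly, this is a family of rational curves which joins any two general fibers, and whose trace on a fiber generates that fiber.

\begin{thmintro}[=Theorem \ref{thm-crit}]\label{thm1}
Let $Y$ be a smooth projective variety of dimension $2n$ over $\Fp$. Let $f:Y\to B$ and $g:Y\to C$ be abelian fibrations over bases of dimension $n$. Suppose that
\begin{enumerate}
\item[(a)] $(f,g):Y\to B\times C$ is finite;
\item[(b)] $g$ has a connecting family;
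\item[(c)] for some prime $\ell_0\neq p$, every open subgroup of the $\ell_0$-adic monodromy group of $g$ contains an element without the eigenvalue $1$.
\end{enumerate}
Then any two closed points of $Y$ are joined by a chain of rational curves.
\end{thmintro}

The main application is to \hk manifolds, that is, simply connected compact K\"ahler manifolds whose holomorphic $2$-forms are spanned by a symplectic form. A class in $H^2$ is \emph{isotropic} if it is nonzero and has square zero for the Beauville--Bogomolov form $q$.

\begin{thmintro}[=Theorem \ref{thm-main}]\label{thm2}
Let $\mc X\to S$ be a smooth projective morphism, with $S$ of finite type over $\Z$. Suppose that every complex fiber is a \hk manifold of dimension $\ge 4$ with $b_2\ge 5$ and with an isotropic divisor class. Then for all large $p$ and all $s\in S(\Fp)$, any two closed points of $\mc X_s$ are joined by a chain of rational curves. In particular, every closed point of $\mc X_s$ lies on a rational curve.
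\end{thmintro}

An isotropic divisor class exists if there is a Lagrangian fibration. By Meyer's theorem it also exists if the Picard number is at least $5$. All known \hk manifolds have $b_2\ge 7$. Nothing is assumed about the deformation type, sections, or singular fibers. For a single variety over a number field, the theorem covers all but finitely many primes.

We do not prove the whole conjecture. The method gives nothing for K3 surfaces or for manifolds without an isotropic class, and we give no explicit bound on $p$. The proof of Theorem \ref{thm2} uses the \hk SYZ theorem, proved in the recent preprints \cite{EM,OAI}. For the four known deformation types this input is in the published literature (see \cite{SV} and the references there).

There are two main steps. The first is arithmetic. We link the fibers through two given points by three rational curves, so that consecutive curves meet a common fiber. The gaps in this broken chain are torsion points. By Kummer theory we can make their orders prime to any given integer. A fiberwise multiplication map then closes all the gaps while fixing the two given points. The second step is geometric: every \hk manifold as in Theorem \ref{thm2} is dominated by one to which Theorem \ref{thm1} applies (Theorem \ref{thm-twist}).

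\subsection*{Relation to other work}
Anderson and Indik \cite{AI} showed that a curve over $\Fp$ surjects onto each primary part of its Jacobian. Results of this kind for subvarieties of a fixed group appear in \cite{BT05,Po}. We need a version in which the abelian variety moves. Its link with fixed points of Frobenius elements (Lemma \ref{lem-cheb}) is modeled on Pink's work over number fields \cite{Pi}.

Bogomolov and Tschinkel used twists that dominate a given elliptic K3 surface in \cite{BT00}. For twists of Lagrangian fibrations see \cite{Ma14,Ve15,AR}. In his work on potential density, Gong \cite{Go} dominates a fibered \hk manifold of known type by a twist with two rational Lagrangian fibrations. Theorem \ref{thm-twist} refines this construction. It holds for every deformation type with $b_2\ge5$, both fibrations are regular, they define a finite map, and one of them has big monodromy.

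Varvak \cite{Va} proved that the monodromy of a non-isotrivial Lagrangian fibration is absolutely irreducible. We need this for subgroups of finite index, where it can fail, for instance for Hilbert schemes of elliptic K3 surfaces.

\subsection*{Structure of the paper}
Section \ref{sec-crit} contains the proof of Theorem \ref{thm1}. Section \ref{sec-app1} applies it to \hk manifolds with two fibrations. Section \ref{sec-mon} shows that a very general Lagrangian fibration has big monodromy. Section \ref{sec-app2} constructs the twist and proves Theorem \ref{thm2}.

\section{Proof of Theorem \ref{thm1}}\label{sec-crit}

In this section $k=\Fp$, so every $k$-point of an abelian variety over $k$ is torsion. For a variety $V$, we write $V(k)/R$ for the quotient of $V(k)$ by the equivalence relation generated by the images of morphisms $\P^1\to V$.

\begin{defin}
An \emph{abelian fibration} is a surjective morphism $g:Y\to C$ of projective varieties whose generic fiber is a torsor under an abelian variety. Its \emph{$\ell$-adic monodromy group} is the image of the absolute Galois group of $k(C)$ acting on the $\ell$-adic Tate module of this abelian variety.
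\end{defin}

Over a smooth dense open set $C^\circ$, the restriction $Y^\circ\to C^\circ$ is a torsor under an abelian scheme $A$, and has a finite \'etale multisection of some degree $d$. Summing the differences with the points of the multisection gives a map $\tau:Y^\circ\to A$ with $\tau(y+a)=\tau(y)+da$. For $m\equiv 1 \pmod d$, $m>0$, define a surjective morphism $[m]:Y^\circ\to Y^\circ$ by
\begin{equation}\label{eq-mult}
[m]y=y+\tfrac{m-1}{d}\,\tau(y),\qquad\text{so that}\qquad [m](y+a)=[m]y+ma .
\end{equation}
We say that an irreducible subset of a torsor under an abelian variety \emph{generates} it if the subset lies in no orbit of a proper abelian subvariety.

\begin{defin}\label{def-conn}
A \emph{connecting family} for $g$ is an irreducible variety $W$ with morphisms $y,y':W\to Y^\circ$ such that, setting $c=g\circ y$ and $c'=g\circ y'$:
\begin{enumerate}
\item for every $w$, the points $y(w)$ and $y'(w)$ lie on a common rational curve;
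\item $(c,c'):W\to C^\circ\times C^\circ$ is \'etale;
\item for every geometric point $z$ of $C^\circ$ and every irreducible component $D$ of $c^{-1}(z)$, the set $y(D)$ generates $Y_z$; and the same holds for $c'$ and $y'$.
\end{enumerate}
\end{defin}

\begin{thm}\label{thm-crit}
Let $Y$, $f$, $g$ satisfy the assumptions of Theorem \ref{thm1}. Then $Y(k)/R$ is a single point.
\end{thm}

\begin{proof}
By Proposition \ref{prop-three} below, there is a dense open set $U\subset C$ such that all closed points of $O=g^{-1}(U)$ are equivalent. By (a), every component of every fiber of $f$ has dimension $n$ and maps onto $C$. Hence $O$ is dense in every fiber of $f$, and Proposition \ref{prop-all} applies.
\end{proof}

For the first of these propositions we need some Kummer theory. Fix an integer $N\ge1$, which may be divisible by $p$. Let $A\to Z$ be an abelian scheme of constant $p$-rank over a smooth irreducible variety, and let $P$ be a section. Using points of the geometric generic fiber, form
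\[
T_N(A)=\prod_{\ell\mid N}T_\ell(A),\qquad E(P)=\{(Q_j)_{j\ge0}\;:\;Q_0=P,\ NQ_{j+1}=Q_j\}.
\]
Then $E(P)$ is a torsor under $T_N(A)$. Since the $p$-rank is constant, the Galois action on $E(P)$ factors through $\pi_1(Z)$. It is an action by affine transformations.

\begin{lemma}\label{lem-const}
Let $A$ be an abelian variety over an algebraically closed field, and let $P:Z\to A$ be a morphism whose image generates $A$. Then $\pi_1(Z)$ acts on $E(P)$ through an open group of translations.
\end{lemma}

\begin{proof}
The action is given by a homomorphism $\pi_1(Z)\to T_N(A)$, which is additive in $P$. Let $I$ be its image and let $r=\dim A$. The map $Z^{2r}\to A$ sending $(u_i,v_i)$ to $\sum (P(u_i)-P(v_i))$ is dominant. So $\pi_1(Z^{2r})$ has open image in $\pi_1(A)$, and hence in its quotient $T_N(A)$. By additivity, this image is contained in $I$.
\end{proof}

\begin{lemma}\label{lem-cheb}
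Let $Z$ be defined over $k$, and let $A=A'\times_Z A''$ and $P=(P',P'')$. Suppose that every translation in some open subgroup of $T_N(A'')$ is induced by an element of $\pi_1(Z)$ acting trivially on $E(P')$. If $P'(t)$ has order prime to $N$ for some $t\in Z(k)$, then $P(t')$ has order prime to $N$ for some $t'\in Z(k)$.
\end{lemma}

\begin{proof}
Choose a model over a finite field, and let $G$ be the image of the arithmetic fundamental group acting on $E(P)$. The Frobenius element $F_t$ of a closed point $t$ has a fixed point in $E(P)$ if and only if $P(t)$ is infinitely $N$-divisible in the finite group $A_t(\kappa(t))$. This means that $P(t)$ has order prime to $N$. By Weil's theorem, no eigenvalue of $F_t$ on $T_N(A)$ is a root of unity.

Let $\Sigma$ be the set of $\gamma\in G$ which have a fixed point and for which $\gamma-1$ is injective on $T_N(A)$. The set $\Sigma$ is open. Indeed, for $e\in E(P)$, having a fixed point means $\gamma e-e\in(\gamma-1)T_N(A)$, and this subgroup has finite index and is locally constant in $\gamma$. By Chebotarev's theorem, it suffices to show that $\Sigma\ne\emptyset$.

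Take $t$ as in the statement and any $e''\in E(P'')$. For large $j$, the element $F=F_t^{j!}$ is close to the identity. So the translation by $e''-Fe''$ is induced by some $u\in G$ acting trivially on $E(P')$. Then $uF$ fixes $e''$ and a point of $E(P')$, and it has the same linear part as $F$. Thus $uF\in\Sigma$.
\end{proof}

\begin{lemma}\label{lem-coinv}
Suppose that $g$ satisfies (c). Then for every prime $\ell$, including $\ell=p$, the space $T_\ell(A)\otimes\Q_\ell$ has no nonzero coinvariants under any open subgroup of the monodromy group.
\end{lemma}

\begin{proof}
Suppose otherwise. The subgroup defines an \'etale cover $C'$ of an open subset of $C^\circ$ on which the $p$-rank is constant. Take a geometrically connected model of $C'$ over a finite field. Its fundamental group acts on the coinvariants through the degree map to $\widehat\Z$. Let $\alpha$ be an eigenvalue of the generator.

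For every closed point $t$, the number $\alpha^{\deg t}$ is a root of the characteristic polynomial of the Frobenius endomorphism of $A_t$. So $\alpha$ is algebraic, and we may view it as an $\ell_0$-adic unit. The continuous function $\gamma\mapsto\det(\alpha^{\deg\gamma}-\gamma\mid T_{\ell_0}(A))$ vanishes on Frobenius elements, hence identically. Taking $\deg\gamma=0$ contradicts (c).
\end{proof}

\begin{prop}\label{prop-three}
Let $g:Y\to C$ be an abelian fibration over $k$ satisfying (b) and (c), and put $U=c(W)\cap c'(W)$. Then any two closed points $x,x'$ of $g^{-1}(U)$ are joined by a chain of at most three rational curves.
\end{prop}

\begin{proof}
Let $N=d\cdot\ord\tau(x)\cdot\ord\tau(x')$. Consider the triples $(w_1,w_2,w_3)\in W^3$ with
\[
c(w_1)=g(x),\qquad c'(w_1)=c(w_2)=:z_1,\qquad c'(w_2)=c(w_3)=:z_2,\qquad c'(w_3)=g(x').
\]
They form a nonempty scheme, which is \'etale over $C^\circ\times C^\circ$ via $(z_1,z_2)$. Let $Z$ be an irreducible open subset on which $A_{z_1}$ and $A_{z_2}$ have constant $p$-rank. The four gaps
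\[
P_0=y(w_1)-x,\quad P_1=y(w_2)-y'(w_1),\quad P_2=y(w_3)-y'(w_2),\quad P_3=x'-y'(w_3)
\]
are sections of abelian schemes $A_0,\dots,A_3$ over $Z$.

It suffices to find a point of $Z(k)$ where all $P_i$ have order prime to $N$. Indeed, we can then choose $m\equiv1\pmod N$ divisible by these orders. By \eqref{eq-mult}, the map $[m]$ fixes $x$ and $x'$ and closes the four gaps. The images of the three rational curves form the required chain.

Write $E_i=E(P_i)$ and $K=k(Z)$. For $i=1,2$, let $K_i=k(z_i)\subset K$. Let $H_i$ be the absolute Galois group of $K\overline{K}_i$, a normal subgroup of that of $K$. The fields $K_1$ and $K_2$ are algebraically independent and $K$ is finite over $K_1K_2$. Hence $H_2$ has open image in the absolute Galois group of $K_1$, and vice versa. The point $w_1$ is algebraic over $K_1$, and $w_3$ is algebraic over $K_2$. Lemma \ref{lem-const} and Definition \ref{def-conn}(3) now give:
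\begin{itemize}
\item $H_1$ acts trivially on $E_0$, and through an open group of translations on each of $E_1$, $E_3$;
\item $H_2$ acts trivially on $E_3$, and through an open group of translations on each of $E_2$, $E_0$.
\end{itemize}
In particular, $\pi_1(Z)$ acts on $E_0\times E_3$ through an open group of translations. By Lemma \ref{lem-cheb} with $A'=0$, the section $(P_0,P_3)$ has order prime to $N$ at some point.

The normal subgroup $H_1\cap H_2$ acts trivially on $E_0\times E_3$. It acts on $E_1\times E_2$ through a closed group $I$ of translations. We claim that $I$ is open. Fix $\ell\mid N$, put $V_i=T_\ell(A_i)\otimes\Q_\ell$, and let $I_\ell\subset V_1\oplus V_2$ be the span of the $\ell$-part of $I$.

Let $h_1\in H_1$ translate $E_1$ by $v$, and let $h_2\in H_2$. Their commutator lies in $H_1\cap H_2$ and translates $E_1$ by $(h_2-1)v$. By Lemma \ref{lem-coinv} these vectors span $V_1$, so $I_\ell$ surjects onto $V_1$. Since $H_2$ acts trivially on $V_2$, for $(v_1,v_2)\in I_\ell$ we get
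\[
((h_2-1)v_1,0)=(h_2-1)(v_1,v_2)\in I_\ell .
\]
By Lemma \ref{lem-coinv} again, $I_\ell\supset V_1\oplus0$. By symmetry $I_\ell\supset 0\oplus V_2$, and the claim follows.

We conclude by applying Lemma \ref{lem-cheb} with $P'=(P_0,P_3)$ and $P''=(P_1,P_2)$.
\end{proof}

It remains to treat the points outside $g^{-1}(U)$. The next lemma is well known (cf.\ \cite{KS}). An \emph{arc} is a $k[[u]]$-point.

\begin{lemma}\label{lem-funct}
Let $\varphi:V\dashrightarrow Y$ be a rational map, with $V$ smooth and $Y$ proper. There is a map $\varphi_*:V(k)/R\to Y(k)/R$ such that $\varphi_*[v]=[y]$ for every point $(v,y)$ in the closure of the graph of $\varphi$.
\end{lemma}

\begin{proof}
For each such $(v,y)$, there is an arc centered at $v$, with generic point in the domain of $\varphi$, along which $\varphi$ has limit $y$. Since $V$ is smooth, two such arcs at $v$ are the restrictions to the two axes of a morphism $\operatorname{Spec}k[[u,u']]\to V$. The induced rational map to $Y$ is resolved by blowing up closed points. The exceptional fiber is a tree of rational curves, so the two limits are equivalent.

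Now let $\P^1\to V$ be a morphism. By smoothness, its generic point extends to a $k(t)[[u]]$-point of $V$ whose generic point lies in the domain of $\varphi$. Taking the limit at $u=0$ lifts $\P^1\to V$ to the closure of the graph. So $\varphi_*$ is constant along $\P^1$.
\end{proof}

\begin{prop}\label{prop-all}
Let $f:Y\to B$ be an abelian fibration over $k$, with $Y$ smooth and all fibers of the same pure dimension. Let $O\subset Y$ be an open set that is dense in every fiber. If $O(k)$ lies in one class $\mathfrak o\in Y(k)/R$, then $Y(k)/R=\{\mathfrak o\}$.
\end{prop}

\begin{proof}
We use the notation $Y^\circ$, $d$, $\tau$, $[m]$ for $f$. Each $[m]$ is dominant, so $[m]_*\mathfrak o=\mathfrak o$.

Let $x\in Y(k)$. Choose a smooth pointed curve $(\Gamma,o)\to(Y,x)$ whose image meets $Y^\circ$. Let $F$ be the generic fiber of $Y\times_B\Gamma\to\Gamma$. After a finite base change, $F$ has a point where $\tau$ vanishes. With this origin, $F$ is an abelian variety on which $[m]$ is multiplication by $m$.

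After a further base change, and after shrinking $\Gamma$, the variety $F$ extends to a semiabelian scheme $\mc G$. Mumford's construction embeds $\mc G$ as an open subset in a regular scheme $\mc P$, projective over $\Gamma$ \cite[\S\S3--4]{Ku}. Let $J_0$ be the abelian part of $\mc G_o$. The reduced fiber $\mc P_o$ is the quotient by the period lattice of a bundle over $J_0$, whose fiber is a connected, locally finite union of complete toric varieties. The lattice acts on $J_0$ by translations. Since $k=\Fp$, it acts through a finite group; let $J$ be the quotient abelian variety. We obtain a morphism $\pi:\mc P_o\to J$ whose fibers are connected by chains of rational curves. It restricts to a surjective homomorphism on $\mc G_o$.

By Lemma \ref{lem-funct}, the rational map $\mc P\dashrightarrow Y$ induces a map $\theta:J(k)\to Y(k)/R$. The curve $\Gamma\to Y$ defines a section of $\mc P$, so $[x]$ lies in the image of $\theta$. Computing limits along arcs in $\mc G$ gives
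\begin{equation}\label{eq-equiv}
\theta(ma)=[m]_*\theta(a).
\end{equation}

We claim that $\theta=\mathfrak o$ on a dense open set $J^*\subset J$. Let $\mc Y$ be the normalization of the closure of $F$ in $Y\times_B\Gamma$. Its fiber $\mc Y_o$ is finite over a fiber of $f$ and has the same pure dimension. So the preimage $O'$ of $O$ is dense in $\mc Y_o$. Let $\mc Z$ be the closure of the graph of $\mc P\dashrightarrow\mc Y$. By Zariski's main theorem, the proper surjections
\[
\alpha:\mc Z_o\to\mc P_o\to J,\qquad \beta:\mc Z_o\to\mc Y_o
\]
have connected fibers. For $z\in\mc Z_o(k)$, the class $\theta(\alpha(z))$ is that of the image of $\beta(z)$ in $Y$.

The sets $\alpha(\beta^{-1}(y))$ form a proper family of connected subsets of the normal proper variety $J$. By the quotient theorem \cite[IV.4.16]{Ko}, there are a dense open set $J^\circ\subset J$ and a proper surjection $\rho:J^\circ\to Q$ whose fibers are classes of the equivalence relation generated by this family. In particular, $\theta$ is constant on the fibers of $\rho$.

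Moreover, $\alpha^{-1}(J^\circ)=\beta^{-1}(V)$ for an open set $V\subset\mc Y_o$, and $\rho\circ\alpha$ descends to a continuous surjection $V\to Q$. The image of $O'\cap V$ in $Q$ is therefore dense. It is also constructible, so it contains a dense open set. The preimage $J^*$ of this open set proves the claim.

Finally, let $a\in J(k)$ and $N=d\cdot\ord a$. Points of order prime to $N$ are dense in $J$, so there is such a point $u$ with $a+u\in J^*$. Choose $m\equiv1\pmod N$ divisible by $\ord u$. Then $m(a+u)=a$, and \eqref{eq-equiv} gives $\theta(a)=[m]_*\mathfrak o=\mathfrak o$. Hence $[x]=\mathfrak o$.
\end{proof}

\section{Applications I: manifolds with two Lagrangian fibrations}\label{sec-app1}

From now on we work over $\C$, and \hk manifolds have dimension $2n\ge4$. The symplectic form is denoted by $\sigma$. A \emph{Lagrangian fibration} $g:Y\to C$ is a surjection with connected fibers onto a normal projective variety of dimension $n$. Its fibers are Lagrangian of pure dimension $n$, and the smooth ones are abelian varieties \cite{Mat00}.

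Let $V=H^1(Y_z,\Q)$ for a smooth fiber $Y_z$. Let $G\subset GL(V)$ be the Zariski closure of the monodromy group, and $G^0$ its identity component. The restriction $H^2(Y,\Q)\to H^2(Y_z,\Q)$ has rank one \cite{Mat16}, so the invariant cycle theorem gives
\begin{equation}\label{eq-inv}
\dim(\textstyle\bigwedge^2V)^G=1 .
\end{equation}
Since $n\ge2$, it follows that $G\neq1$.

\begin{defin}
The fibration $g$ has \emph{big monodromy} if $G^0$ acts absolutely irreducibly on $V$.
\end{defin}

\begin{thm}\label{thm-two}
Let $Y$ be a projective \hk manifold with Lagrangian fibrations $f:Y\to B$ and $g:Y\to C$. Suppose that $(f,g)$ is finite and that $g$ has big monodromy. Then $(Y,f,g)$ has a model over a finitely generated ring $R\subset\C$ whose fibers over all $\Fp$-points of $\operatorname{Spec}R$ satisfy the assumptions of Theorem \ref{thm1}.
\end{thm}

We first record a consequence of the work of Hwang and Oguiso. A prime divisor $E\subset Y$ is \emph{vertical} if it does not dominate the base. Let $\gamma_E\in GL(V)$ be the monodromy along the image of a small loop around $E$. Since $Y$ is simply connected, the conjugates of the $\gamma_E$ generate the monodromy group.

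\begin{lemma}\label{lem-local}
Let $E$ be a vertical prime divisor of a projective Lagrangian fibration $g$.
\begin{enumerate}
\item If $E$ is not uniruled, then $\gamma_E=1$.
\item If $E=g^{-1}(g(E))$ as sets, then $\gamma_E$ has at most two eigenvalues different from $1$, counted with multiplicity, and these are not real.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $g(E)$ is a component of the discriminant. We use two facts about its general fiber, which hold locally on the base \cite[Theorem 1.3, Proposition 2.2]{HO}. First, either the reduced fiber is smooth and irreducible, or the normalization of each component is a $\P^1$-bundle over its Albanese variety. Second, the Hamiltonian fields of $n-1$ coordinates on $g(E)$ are everywhere independent along the fiber; they are transverse to the rulings.

In both cases of the lemma, it follows that $g^*g(E)=\mu E$ for some $\mu$, near a general point of $g(E)$. Extract a $\mu$-th root of a local equation of $g(E)$ and normalize. This gives an \'etale cover of the total space. It is a Lagrangian fibration with local monodromy $\gamma_E$, whose general special fiber $F_0$ is reduced. If $F_0$ is smooth, then $\gamma_E=1$. This proves (1).

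Suppose that $F_0$ is singular. Over a transverse disc, the flows show that the family is locally the product of $\C^{n-1}$ with a function on a smooth surface. The dualizing sheaf of $F_0$ is trivial, so the conductor has degree $2$ on each ruling. Hence each transverse curve singularity is a node, a cusp, a tacnode, or an ordinary triple point (cf.\ \cite[Theorem 1.4]{HO}). In the last three cases the conductor meets each ruling in only one point, so the singular locus of $F_0$ is connected.

The eigenvalues of the monodromy on the vanishing cohomology of these four singularities are
\[
\{1\},\qquad\{e^{\pm\pi i/3}\},\qquad\{1,\pm i\},\qquad\{1,1,e^{\pm2\pi i/3}\}.
\]
Now (2) follows from the exact sequence $H^1(F_0)\to V\to H^0(\operatorname{Sing}F_0,\Phi)$, where $\Phi$ is the local system of vanishing cohomology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-two}]
The group $G^0$ is a normal subgroup of the Hodge group of a very general fiber of $g$ \cite{An}. The Hodge group is a connected reductive subgroup of $Sp(V)$, and $G^0$ is absolutely irreducible, so the two groups are equal. Thus the very general fiber is simple, and $-1\in G^0$. Elements without the eigenvalue $1$ therefore form a dense open subset of $G^0$. Every subgroup of finite index in the monodromy group contains such an element. This gives (c) over $\C$.

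Next we construct a connecting family over $\C$. The monodromy of $f$ is nontrivial. By Lemma \ref{lem-local}(1), some $f$-vertical prime divisor $D$ is uniruled. It contains a component of a fiber of $f$, so it dominates $C$. Choose a dominant morphism $\psi:\P^1\times M\to D$, with $M$ smooth and irreducible of dimension $2n-2$. Put $W=\P^1\times\P^1\times M$, and let $y,y'$ be the two evaluation maps.

For very general $z\in C$, each component of $c^{-1}(z)$ dominates a divisor in the simple abelian variety $Y_z$. Since $n\ge2$, this divisor generates $Y_z$. The condition is constructible, so it holds for general $z$. The same applies to $c'$.

We claim that $(c,c')$ is dominant. The form $\psi^*\sigma$ is pulled back from $M$. So at a general point $x\in D$, with $z=g(x)$, the tangent line to the rational curve is $(T_xD)^{\perp}$. The form $\sigma$ identifies $T_zC$ with $(T_xY_z)^\vee$. Under this identification, the image of the tangent line is the conormal line of $D\cap Y_z$ at $x$. The Gauss map of a divisor in a simple abelian variety is dominant. Hence the images in $C$ of our curves pass through $z$ in a dense set of directions, and so they sweep out a dense subset of $C$. This proves the claim. Since $\dim W=2n$, a dense open subset of $W$ is a connecting family.

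Spread out all these data over a finitely generated ring $R$ in which $\ell_0$ is invertible. Conditions (a) and (b) are constructible. The geometric $\ell_0$-adic monodromy group is constant over a dense open subset of $\operatorname{Spec}R$ \cite[Theorem 8.18.2]{Ka}. Localizing $R$ finishes the proof.
\end{proof}

\section{The monodromy of a general Lagrangian fibration}\label{sec-mon}

We write $T(Y)\subset H^2(Y,\Q)$ for the transcendental Hodge structure of $Y$.

\begin{prop}\label{prop-big}
Let $Y$ be a projective \hk manifold of Picard number $2$ with $\End_{\mathrm{Hdg}}T(Y)=\Q$. Then every Lagrangian fibration $g:Y\to C$ has big monodromy.
\end{prop}

\begin{proof}
A vertical prime divisor $E$ is $q$-orthogonal to the isotropic class pulled back from $C$. Since the Picard number is $2$, it is proportional to that class. So $E$ contains every fiber that it meets, and Lemma \ref{lem-local}(2) applies to every $\gamma_E$. By Bakker's theorem \cite{Ba}, the period map of $g$ is either constant or generically finite.

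Suppose that it is constant. Then $G$ is finite and preserves $V^{1,0}$. By \eqref{eq-inv}, $V^{1,0}$ is an irreducible representation. Some $\gamma_E$ is nontrivial, and its trace on $V^{1,0}$ is not real. Hence $V^{1,0}\not\cong V^{0,1}$, and $L=\End_G(V)$ is an imaginary quadratic field acting on the variation of Hodge structure $V$.

The Leray spectral sequence of $Y^\circ\to C^\circ$ degenerates and respects mixed Hodge structures \cite{Ar}. The form $\sigma$ vanishes on the fibers and is not pulled back from the base. So the weight two part of $H^1(C^\circ,V)$ is the sum of $T(Y)$ and a Hodge structure of type $(1,1)$. Then $L$ acts on $T(Y)$, a contradiction.

Thus the period map is generically finite. At a general point, identify $T_zC$ with $V^{1,0}$ by means of $\sigma$. Let $\vartheta_u:V^{1,0}\to V^{0,1}$ be the derivative of the period map in the direction $u$, and let $\langle\,,\rangle$ be the polarization. The form
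\[
\chi(u,v,w)=\langle\vartheta_uv,w\rangle
\]
is symmetric \cite{DM}, and $u\mapsto\chi(u,\cdot,\cdot)$ is injective. In particular, the vectors $\vartheta_uv$ span $V^{0,1}$.

Let $\mc E=\End_{G^0}(V)$. By the theorem of the fixed part, $\mc E$ is a Hodge structure whose elements commute with all $\vartheta_u$. An element of type $(1,-1)$ kills $V^{1,0}$, hence all $\vartheta_uv$, so it is zero. Therefore $\mc E$ has type $(0,0)$.

For $\phi\in\mc E$ with adjoint $\phi^\dagger$, we have $\chi(u,\phi v,w)=\chi(u,v,\phi^\dagger w)$. By symmetry, $\phi$ can be moved between any two arguments at the cost of taking the adjoint. Move it from the first argument to the third, once directly and once through the second. This gives $\phi=\phi^\dagger$. Since $\dagger$ is a positive anti-involution, $\mc E\otimes\R\cong\R^r$. So $V_\R$ is an orthogonal sum of symplectic spaces $V_1,\dots,V_r$, which are permuted by $G$.

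Suppose that some $\gamma_E$ permutes $e\ge2$ of them cyclically. Their sum has dimension $\ge4$, so $1$ is an eigenvalue on it with multiplicity $\ge2$. Every $e$-th root of unity has the same multiplicity, contradicting Lemma \ref{lem-local}(2). Hence $G$ preserves each $V_i$, and $r=1$ by \eqref{eq-inv}. Thus $\mc E=\Q$. As $G^0$ is reductive, it acts absolutely irreducibly.
\end{proof}

\section{Applications II: manifolds with an isotropic class}\label{sec-app2}

The following theorem reduces the general case to that of Section \ref{sec-app1}.

\begin{thm}\label{thm-twist}
Let $X$ be a projective \hk manifold of dimension $\ge4$ with $b_2\ge5$ and with an isotropic divisor class. Then there is a dominant rational map $Y\dashrightarrow X$, where $Y$ is a projective \hk manifold satisfying the assumptions of Theorem \ref{thm-two}.
\end{thm}

We first derive its consequences.

\begin{thm}\label{thm-main}
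Let $\mc X\to S$ be as in Theorem \ref{thm2}. For all large $p$ and all $s\in S(\Fp)$, the set $\mc X_s(\Fp)/R$ is a single point.
\end{thm}

\begin{proof}
By Noetherian induction, it suffices to treat a dense open subset of $S$ when $S$ is integral and dominates $\operatorname{Spec}\Z$. Embed the function field of $S$ in $\C$, and apply Theorems \ref{thm-twist} and \ref{thm-two} to the resulting fiber $X$. After enlarging $R$, we have a dominant morphism $\operatorname{Spec}R\to S$, and $Y\dashrightarrow X$ spreads out to a dominant rational map on every fiber. Theorem \ref{thm1} and Lemma \ref{lem-funct} give the conclusion for all $\Fp$-points in the image of $\operatorname{Spec}R$. This image contains a dense open set.
\end{proof}

\begin{cor}
Fix $n\ge2$ and $r\ge1$, and let $p$ be large in terms of $n$ and $r$. Let $\Sigma$ be a K3 surface over $\Fp$ with an ample line bundle $H$ of degree $2(n-1)r^2$. Then any two closed points of the Hilbert scheme $\Sigma^{[n]}$ are joined by a chain of rational curves.
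\end{cor}

\begin{proof}
These surfaces form a bounded family over $\Z$. If $2\delta$ is the class of the Hilbert--Chow divisor, then $H-r\delta$ is isotropic.
\end{proof}

The proof of Theorem \ref{thm-twist} uses the following known results. For a projective \hk manifold, $W_{\mathrm{Exc}}$ is the group generated by the reflections in prime exceptional divisors. It consists of monodromy operators.

\begin{enumerate}
\item[(F1)] On a component of the moduli space of marked \hk manifolds, the period map is a surjective local isomorphism. The monodromy group has finite index in $O(H^2(X,\Z))$. If two projective members have the same period, the isometry given by the markings is induced by a birational map, up to an element of $W_{\mathrm{Exc}}$ \cite{Ve13,Ma11}.
\item[(F2)] Up to sign, the $W_{\mathrm{Exc}}$-orbit of an isotropic divisor class contains exactly one class in the closed movable cone. This class is nef on some birational \hk model \cite{Ma11,MZ}.
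\item[(F3)] A multiple of a nef isotropic divisor class defines a Lagrangian fibration \cite{EM,OAI}.
\item[(F4)] A Lagrangian fibration extends over the small deformations on which its class remains of type $(1,1)$ \cite{Mat16}.
\item[(F5)] If $b_2\ge5$, there is a constant $c_0$, depending only on the deformation type, with the following property. Every class of positive square on the boundary of the nef cone is orthogonal to some $r\in\NS$ that is positive on ample classes and satisfies $-c_0\le q(r)<0$ \cite{AV15,AV20}.
\end{enumerate}

By (F2) and (F3), we may assume that $X$ has a Lagrangian fibration $f:X\to B$. Let $\eta$ be the class of the pullback of an ample line bundle on $B$. Choose a rational ample class $h$ with $q(h,\eta)=1$, and write $h=e+\lambda\eta$ with $e$ isotropic. Then $q(e,\eta)=1$ and $\lambda>0$. The space
\[
\Pi=\langle e,\eta\rangle^\perp\subset H^2(X,\Q)
\]
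has signature $(2,b_2-4)$. It is the orthogonal sum of $\Pi'=T(X)$ and a negative definite space $\Pi''$ of divisor classes. We write $v=v'+v''$ accordingly. For $s\in\Pi$, put
\[
\sigma_s=\sigma-q(s,\sigma)\eta,\qquad e_s=e+s-\tfrac12q(s)\eta .
\]
The class $e_s$ is isotropic, and the rational classes orthogonal to $\sigma_s$ form the space $\Q e_s\oplus\Q\eta\oplus\Pi''$.

\begin{lemma}\label{lem-twist}
For $s\in\Pi$ close to $0$, there is a small deformation $f_s:X_s\to B$ of $f$, with period $\sigma_s$, on which $e_s+\lambda\eta$ is ample. Moreover, there are a full lattice $L\subset\Pi$ and an integer $d>0$ such that $X_s$ rationally dominates $X$ whenever $ms\in L$ for some positive $m\equiv1\pmod d$.
\end{lemma}

\begin{proof}
We use the Shafarevich--Tate family (cf.\ \cite{Ma14,Ve15,AR}). Let $u_{ij}$ be transition functions for the chosen line bundle, on an open cover $\{U_i\}$ of $B$. Define vector fields $\xi_{ij}$ by $\iota_{\xi_{ij}}\sigma=f^*d\log u_{ij}$. They are vertical, complete and symplectic, and they commute. Their flows act on smooth fibers by translations.

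Reglue the sets $f^{-1}(U_i)$ by the maps $\exp(t\xi_{ij})$. This gives a family of symplectic manifolds fibered over $B$. The derivative in $t$ of the class of the symplectic form is given by the cocycle $f^*d\log u_{ij}$, so it is a constant nonzero multiple of $\eta$. This yields $X_s$. The class $e_s+\lambda\eta$ is rational, of type $(1,1)$ on $X_s$, and close to $h$. It is therefore ample.

Let $K=\C(B)$. Let $P_s$ be the generic fiber of $f_s$, and let $A_K$ be the Albanese variety of $P_0$. The action of $A_K$ commutes with the gluing maps, so $P_s$ is an $A_K$-torsor. Likewise, the fiberwise rational map $(x,x',y)\mapsto x+(x'-y)$ glues to a map
\[
P_{s_1}\times P_{s_2}\times P_0\to P_{s_1+s_2}.
\]
The glued maps are meromorphic over each $U_i$, so they are algebraic by Chow's theorem. Hence $\epsilon(s)=[P_s]-[P_0]\in H^1(K,A_K)$ is additive near $0$, and extends to a homomorphism on $\Pi$.

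The group $H^1(K,A_K)$ is torsion. So $\epsilon$ vanishes on a full lattice $L$, and $d[P_0]=0$ for some $d>0$. For $s$ and $m$ as in the statement, $m[P_s]=m[P_0]+\epsilon(ms)=[P_0]$. This gives a surjective morphism $P_s\to P_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-twist}]
We will take $Y=X_s$ and $f=f_s$, with $g$ defined by $e_s$.

\emph{Step 1: the choice of $s$.} Let $\Lambda'$ and $\Lambda''$ be the orthogonal projections of $H^2(X,\Z)$ to $\Pi'$ and $\Pi''$. We may assume that $L\subset\Lambda'\oplus\Lambda''$. Since $b_2\ge5$, we can fix $a\in L$ with $q(a)<0$ and $a'\neq0$. Let $D$ be the largest integer dividing $a'$ in $\Lambda'$, and consider the finite set
\[
\mc N=\{\nu\in\tfrac1D\Lambda''\;:\;q(\nu)\ge-c_0\}.
\]
Let $b\in\Pi$ be a vector such that
\begin{equation}\label{eq-b}
q(b)<0,\qquad a',b'\text{ are linearly independent},\qquad q(\nu,b)\ne0\ \text{ for all }\nu\in\mc N\setminus\{0\}.
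\end{equation}
We impose one more condition on $b$ in Step 3. Let $\Theta_b$ be the Eichler transvection
\[
e\mapsto e,\qquad \eta\mapsto\eta+b-\tfrac12q(b)e,\qquad w\mapsto w-q(b,w)e\quad(w\in\Pi).
\]
For a positive integer $j$, a direct computation gives $\Theta_{jb}(e_a)=me_s=me+v-\frac12q(a)\eta$, where
\begin{equation}\label{eq-s}
m=1-jq(a,b)+\tfrac14j^2q(a)q(b),\qquad v=a-\tfrac12jq(a)\,b,\qquad s=v/m .
\end{equation}
From now on $j$ is large and sufficiently divisible. Then $m$ is a positive integer with $m\equiv1\pmod d$, the vector $v$ lies in $L$, and $s$ is small. By Lemma \ref{lem-twist}, $X_s$ dominates $X$. By (F1), $\Theta_{jb}=\Theta_b^{\,j}$ is a monodromy operator.

Moreover, the largest integer dividing $v'$ in $\Lambda'$ is $D$. To see this, choose an integral linear form $\phi$ on $\Lambda'$ with $\phi(b')=0\neq\phi(a')$. Any integer dividing $v'$ divides $\phi(v')=\phi(a')$. For $j$ sufficiently divisible, $v'\equiv a'$ modulo $\phi(a')\Lambda'$, and the assertion follows.

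\emph{Step 2: the class $e_s$ is nef on $X_s$.} Suppose not. Then $e_s+\lambda_0\eta$ lies on the boundary of the nef cone for some $0<\lambda_0<\lambda$. By (F5), there is $r\in\NS(X_s)$ with
\[
-c_0\le q(r)<0,\qquad q(r,\eta)>0,\qquad q(r,e_s)<0 .
\]
Write $r=\beta\,me_s+\kappa\eta+\nu$ with $\nu\in\Pi''$. Then $\beta>0$. Projecting to $\Pi'$ gives $\beta v'\in\Lambda'$, so $\beta\in\frac1D\Z$. The other components of $r$ then show that $\nu\in\frac1D\Lambda''$, and that $\kappa$ lies in a discrete subgroup of $\Q$ independent of $j$. In the identity
\[
q(r)=2\beta\,q(r,me_s)+q(\nu),
\]
both terms are $\le0$. Hence $\nu\in\mc N$ and $|q(r,me_s)|\le c_0D/2$. On the other hand,
\[
q(r,me_s)=\kappa m+q(\nu,a)-\tfrac12j\,q(a)\,q(\nu,b).
\]
Since $m$ grows like $j^2$, for large $j$ the bound forces $\kappa=0$. By \eqref{eq-b}, it then forces $\nu=0$. So $q(r,e_s)=0$, a contradiction.

By (F3), $e_s$ defines a Lagrangian fibration $g$ on $X_s$. The map $(f_s,g)$ is finite because $e_s+\lambda\eta$ is ample.

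\emph{Step 3: for a suitable $b$, the fibration $g$ has big monodromy.} Consider the marked manifolds in the component of $X$ on which $\pm e_a$ defines a Lagrangian fibration with big monodromy. Let $\mc U$ be the set of their periods. Loops in the base of the smooth part of a fibration persist under small deformations, so the monodromy group can only grow. By (F1) and (F4), $\mc U$ is open in the set of periods orthogonal to $e_a$.

The plane $\langle e,e_a\rangle$ is hyperbolic, since $q(e,e_a)=-\frac12q(a)\ne0$. Let $\mc Q$ be the quadric of isotropic lines in $\langle e,e_a\rangle^\perp_\C$. It is irreducible and lies in no hyperplane, because $b_2\ge5$. Periods in $\mc Q$ belong to projective manifolds. Outside countably many proper subvarieties of $\mc Q$, these manifolds have Picard number $2$ and $\End_{\mathrm{Hdg}}T=\Q$. By (F1)--(F3) and Proposition \ref{prop-big}, all such periods lie in $\mc U$.

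For $b\in\Pi_\C$ with $q(b)\neq0$, put
\[
\sigma^b=\sigma-\frac{2q(b,\sigma)}{q(b)}\,b,\qquad \omega(b)=\sigma^b+\frac{2q(a,\sigma^b)}{q(a)}\,e .
\]
Then $[\omega(b)]\in\mc Q$, and it is a period when $b$ is real. The rational map $b\mapsto[\omega(b)]$ dominates $\mc Q$. Indeed, if $\sigma_1\in\Pi_\C$ is isotropic and $q(\sigma,\sigma_1)\neq0$, then $\sigma^b=\sigma_1$ for $b=\sigma-\sigma_1$. So a very general real $b$ satisfying \eqref{eq-b} has $[\omega(b)]\in\mc U$. As $\mc U$ is open, we can choose such a $b$ rational.

Change the marking of $X_s$ by $\Theta_{-jb}$. The class $me_s$ becomes $e_a$. With $t=-q(s,\sigma)$, the period becomes
\[
\omega_j=\Theta_{-jb}(\sigma_s)=\sigma-jt\,b+t\eta+t_je,
\]
where $t_j$ is determined by $q(\omega_j,e_a)=0$. By \eqref{eq-s}, $t\to0$ and $jt\to2q(b,\sigma)/q(b)$ as $j\to\infty$. Thus $\omega_j\to\omega(b)$, and $[\omega_j]\in\mc U$ for large $j$.

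Let $Y'$ be a marked manifold with period $\omega_j$ on which $\pm e_a$ defines a fibration $g'$ with big monodromy. By (F1), there is a birational map $Y'\dashrightarrow X_s$ which matches the classes of $g'$ and $g$ up to $W_{\mathrm{Exc}}$. Both classes are movable, so by (F2) they match exactly. The birational map therefore identifies $g'$ with $g$, and $g$ has big monodromy.
\end{proof}

\begin{thebibliography}{Mat16}

\bibitem[AR]{AR} A. Abasheva, V. Rogov, \emph{Shafarevich--Tate groups of holomorphic Lagrangian fibrations}, arXiv:2112.10921.

\bibitem[AV15]{AV15} E. Amerik, M. Verbitsky, \emph{Rational curves on hyperk\"ahler manifolds}, Int. Math. Res. Not. (2015).

\bibitem[AV20]{AV20} E. Amerik, M. Verbitsky, \emph{Collections of parabolic orbits in homogeneous spaces, homogeneous dynamics and hyperk\"ahler geometry}, Int. Math. Res. Not. (2020).

\bibitem[AI]{AI} G. Anderson, R. Indik, \emph{On primes of degree one in function fields}, Proc. Amer. Math. Soc. 94 (1985).

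\bibitem[An]{An} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem[Ara]{Ar} D. Arapura, \emph{The Leray spectral sequence is motivic}, Invent. Math. 160 (2005).

\bibitem[Ba]{Ba} B. Bakker, \emph{A short proof of a conjecture of Matsushita}, arXiv:2209.00604.

\bibitem[BT00]{BT00} F. Bogomolov, Yu. Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. 4 (2000).

\bibitem[BT05]{BT05} F. Bogomolov, Yu. Tschinkel, \emph{Rational curves and points on K3 surfaces}, Amer. J. Math. 127 (2005); arXiv:math/0310254.

\bibitem[DM]{DM} R. Donagi, E. Markman, \emph{Spectral covers, algebraically completely integrable, Hamiltonian systems, and moduli of bundles}, in Lecture Notes in Math. 1620, Springer, 1996.

\bibitem[EM]{EM} P. Engel, M. Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.

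\bibitem[Go]{Go} T. Gong, \emph{On potential density of rational points on hyperkahler varieties}, arXiv:2611.00311.

\bibitem[HO]{HO} J.-M. Hwang, K. Oguiso, \emph{Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration}, Amer. J. Math. 131 (2009).

\bibitem[KS]{KS} B. Kahn, R. Sujatha, \emph{Birational geometry and localisation of categories}, Doc. Math., Extra Volume (2015).

\bibitem[Ka]{Ka} N. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, Princeton, 1990.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[K\"u]{Ku} K. K\"unnemann, \emph{Projective regular models for abelian varieties, semistable reduction, and the height pairing}, Duke Math. J. 95 (1998).

\bibitem[Ma11]{Ma11} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in Complex and differential geometry, Springer, 2011.

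\bibitem[Ma14]{Ma14} E. Markman, \emph{Lagrangian fibrations of holomorphic-symplectic varieties of $K3^{[n]}$-type}, in Algebraic and complex geometry, Springer, 2014.

\bibitem[Mat00]{Mat00} D. Matsushita, \emph{Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. 7 (2000).

\bibitem[Mat16]{Mat16} D. Matsushita, \emph{On deformations of Lagrangian fibrations}, in K3 surfaces and their moduli, Progr. Math. 315, 2016.

\bibitem[MZ]{MZ} D. Matsushita, D.-Q. Zhang, \emph{Zariski F-decomposition and Lagrangian fibration on hyperk\"ahler manifolds}, Math. Res. Lett. 20 (2013).

\bibitem[OAI]{OAI} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture}, preprint, 2026, github.com/openai/math.

\bibitem[Pi]{Pi} R. Pink, \emph{On the order of the reduction of a point on an abelian variety}, Math. Ann. 330 (2004).

\bibitem[Po]{Po} B. Poonen, \emph{Multiples of subvarieties in algebraic groups over finite fields}, Int. Math. Res. Not. (2005).

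\bibitem[SV]{SV} A. Soldatenkov, M. Verbitsky, \emph{The abundance and SYZ conjectures in families of hyperk\"ahler manifolds}, \'Epijournal G\'eom. Alg\'ebrique 9 (2025).

\bibitem[Va]{Va} E. Varvak, \emph{The monodromy of compact Lagrangian fibrations}, arXiv:2504.21740.

\bibitem[Ve13]{Ve13} M. Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. 162 (2013).

\bibitem[Ve15]{Ve15} M. Verbitsky, \emph{Degenerate twistor spaces for hyperk\"ahler manifolds}, J. Geom. Phys. 91 (2015).

\end{thebibliography}

\end{document}
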